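\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ques}[thm]{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\CF}{\widehat{CF}}
\newcommand{\Kh}{\mathit{Kh}}
\newcommand{\rKh}{\widetilde{\mathit{Kh}}}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\rS}{\widetilde{\mathcal{S}}}
\newcommand{\Fil}{\mathcal{F}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ft}{\mathfrak{t}}
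\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\bb}{\boldsymbol{\beta}}

\title[Lasagna Modules and the Floer Homology of the Boundary]{Khovanov Skein Lasagna Modules and the Heegaard Floer Homology of the Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Ozsv\'ath--Szab\'o spectral sequence of a branched double cover from the 4-ball to every 2-handlebody bounded by a rational homology sphere. It starts at the Khovanov skein lasagna module, and we compute its Floer-theoretic limit in terms of a branched double cover of the boundary. It converges when the framings are sufficiently negative. We also show that the mod 2 skein lasagna module of a Mazur manifold with boundary $Y$ has dimension at least $(\dim\HF(Y))^2$. Hence it detects the 4-ball among Mazur manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Morrison, Walker and Wedrich \cite{MWW22} extended Khovanov homology to an invariant $\Sk(W,L)$ of a 4-manifold $W$ and a link $L\subset\partial W$, called the skein lasagna module. For a 2-handlebody, that is $B^4$ with only 2-handles attached, it can be written in terms of the cables of the attaching link \cite{MN22,MWW23}. Ren and Willis \cite{RW24} used this description to distinguish exotic knot traces. Much less is known when there are 1-handles, even for contractible manifolds.

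Chen \cite{Che22} carried out the same construction with link Floer homology. He asked how the resulting Floer lasagna module compares with the Floer homology of the boundary, and whether it is related to $\Sk(W,L)$. McCulloch \cite{McC26} showed that it is infinite dimensional for negative traces of the unknot, by following cobordism maps between cables through a spectral sequence. Zhu \cite{Zhu26} proved further non-vanishing results, and Alishahi, Gorsky and Liu computed the module for a family of knot traces, see \cite[Section 1]{Zhu26}. These results do not connect $\Sk(W,L)$ with Floer theory.

For $W=B^4$ such a connection is classical. Ozsv\'ath and Szab\'o \cite{OS05} constructed a spectral sequence from reduced Khovanov homology to $\HF(\Sigma(L))$, where $\Sigma(L)$ is the branched double cover. In this paper we take up Chen's two questions for the link invariant $\HF(\Sigma(L))$ in place of link Floer homology, and use the answers to bound $\Sk(W,L)$ from below.

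We work over $\F=\F_2$. Call a triple $(W,L,\alpha)$ \textit{admissible} if:
\begin{itemize}
\item $W$ is a compact simply connected smooth oriented 4-manifold whose boundary $Y$ is a rational homology sphere;
\item $L\subset Y$ is a non-empty framed oriented link;
\item $\alpha\in H_2(W,L)$ has boundary $[L]$ and maps to zero in $H_2(W,Y;\F)$.
\end{itemize}
Such an $\alpha$ determines a double cover $\widetilde Y$ of $Y$ branched along $L$, and every such cover arises from some $\alpha$. The summand $\Sk(W,L;\alpha)$ is a direct sum of two copies of a reduced module $\rS(W,L;\alpha)$. For an unknot $U$ we have $\rS(W,U)\cong\Sk(W)$. See Section \ref{sec:las} for these facts.

We say that a framed link $K=K_1\cup\dots\cup K_b$ is \textit{very negative} if it has a diagram in which the framing of each $K_j$ is less than $\mathrm{wr}_j-\mathrm{cr}_j$. Here $\mathrm{wr}_j$ is the writhe of $K_j$ and $\mathrm{cr}_j$ is the number of crossings involving $K_j$. For a knot trace $X_{-n}(K)$ this says that $n$ exceeds twice the number of negative crossings.

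\begin{thm}\label{thm:A}
Let $(W,L,\alpha)$ be admissible, where $W$ is the 2-handlebody of a $b$-component framed link $K$. The Ozsv\'ath--Szab\'o spectral sequences of suitable cables form a direct system with the following properties.
\begin{enumerate}
\item The limit is a spectral sequence with $E_2=\rS(W,L;\alpha)$. Its pages are invariants of $(W,L,\alpha)$.
\item Cobordism maps identify the limit $\mathcal H$ of the abutments with
\[
\HF(\widetilde Y)\otimes\F[T_1^{\pm1},\dots,T_b^{\pm1},s_1,\dots,s_b].
\]
Setting $T_j=1$ and $s_j=0$ gives the evaluation map, which is induced by the branched double covers of $W$.
\item The associated graded space $\gr\,\mathcal H$ embeds in $E_\infty$. If $K$ is very negative, then the filtration of $\mathcal H$ is bounded above and $\gr\,\mathcal H=E_\infty$, so the spectral sequence converges to $\mathcal H$.
\end{enumerate}
\end{thm}

The space $\mathcal H$ is the analogue of the cabled link Floer homology of \cite{Che22,McC26}, so part (2) is a complete computation of a Floer lasagna module. Our second theorem allows handles of all indices and gives a finite dimensional statement.

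\begin{thm}\label{thm:B}
Every admissible triple $(W,L,\alpha)$ determines an exhaustive decreasing filtration of $\HF(\widetilde Y)$ whose associated graded space is a subquotient of $\rS(W,L;\alpha)$, compatibly with the homological grading. Suppose further that $W\cup_Y W'\cong\#^k\CPb$ for some simply connected $W'$ and some $k\geq0$. Then the filtration is finite, and so
\[
\dim\rS(W,L;\alpha)\geq\dim\HF(\widetilde Y).
\]
\end{thm}

For $W=B^4$ this is the rank inequality of \cite{OS05}. Recall that a \textit{Mazur manifold} is a contractible 4-manifold with one handle of each of the indices $0$, $1$ and $2$, and that its double is $S^4$.

\begin{cor}\label{cor:C}
Let $W$ be a compact contractible 4-manifold whose double is $S^4$, and let $d=\dim\HF(\partial W)$. Then $\dim\Sk(W)\geq d^2$, and the part of $\Sk(W)$ in non-zero homological degrees has dimension at least $d(d-1)/2$. If $W$ is a Mazur manifold, then either $W\cong B^4$, in which case $\dim\Sk(W)=1$, or $\dim\Sk(W)\geq9$.
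\end{cor}

Some hypothesis is needed for convergence and for the inequality, since the skein lasagna module vanishes when $W$ contains a sphere of positive square \cite{RW24}. We do not know the optimal one.

\begin{ques}
Is the filtration in Theorem \ref{thm:B} finite whenever $W$ is negative definite or contractible?
\end{ques}

One ingredient of the proof may be useful elsewhere. Baldwin, Hedden and Lobb \cite{BHL19} showed that link cobordisms induce maps of Ozsv\'ath--Szab\'o spectral sequences. We need to know that the map on the abutment is the one induced by the branched double cover of the cobordism, and we prove this in Theorem \ref{thm:funct}. The corresponding statement for singular instanton homology is due to Imori, Sano, Sato and Taniguchi \cite{ISST25}. The spectral sequence of a single cable was studied earlier by Grigsby and Wehrli \cite{GW10}.

\subsection{Organisation}
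Sections \ref{sec:HF} and \ref{sec:las} fix notation for Heegaard Floer homology and skein lasagna modules, and the latter expresses the module of a 2-handlebody as a direct limit. Section \ref{sec:ss} treats cobordism maps on the spectral sequence. In Section \ref{sec:limit} we compute $\mathcal H$. The results stated above are proved in Section \ref{sec:proofs}.

\section{Heegaard Floer Homology}\label{sec:HF}

For a closed connected based 3-manifold $M$, the group $\HF(M)$ includes all $\mathrm{Spin}^c$ structures. A connected cobordism $Z$ with a path between the basepoints induces maps $F_{Z,\ft}$, of which only finitely many are non-zero, and we write $F_Z$ for their sum. We use the following standard properties \cite{OS06,JTZ21,Zem21a,Zem21b}: the composition law, duality, compatibility with the action of $H_1$, and the K\"unneth formula for connected sums. We also use the blow-up formula. It says that $F_{Z\#\CPb,\ft\#\mathfrak s}$ equals $F_{Z,\ft}$ if $c_1(\mathfrak s)$ is $\pm1$ on the exceptional sphere, and is zero otherwise.

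Let
\[
R_n=\F[x_1,\dots,x_n]/(x_1^2,\dots,x_n^2),\qquad \nu=\sum_i\partial/\partial x_i,\qquad \Lambda_n=\ker\nu .
\]
Then $\Lambda_n$ is the exterior algebra generated by the elements $x_i+x_j$. For an $n$-component unlink $J$ we have $\HF(\Sigma(J))=\Lambda_n$. Here $1$ is the top graded generator, and $x_i+x_j$ acts as the preimage of an arc joining the $i$-th and $j$-th components. Under this identification the branched covers of births, deaths and saddles of crossingless diagrams induce Khovanov's maps \cite[Section 6]{OS05}.

\begin{lem}\label{lem:tube}
Adding a tube to a link cobordism along an arc composes the map of its branched double cover with the action of the preimage $\gamma$ of the arc.
\end{lem}

\begin{proof}
The cover changes by surgery on $\gamma$. Factor the cobordism so that it begins with $(M\times I)\natural(S^1\times B^3)$, where $S^1\times B^3$ is a neighbourhood of $\gamma$. This piece induces $y\mapsto y\otimes\theta^+$. Surgery replaces it by $(M\times I)\natural(D^2\times S^2)$, which induces $y\mapsto y\otimes\theta^-=\gamma\cdot(y\otimes\theta^+)$.
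\end{proof}

Now let $\kappa\subset M$ be a rationally null-homologous knot with meridian $\mu$ and a chosen rational Seifert surface. For a longitude $\ell$ let $Z_\ell\colon M_\ell\to M$ be the 2-handle cobordism that undoes the surgery. The cocore of the handle and the rational Seifert surface give a class $\delta\in H_2(Z_\ell;\Q)$. Write $\delta^2=-r(\ell)$, so that $r(\ell+\mu)=r(\ell)+1$, and let $\rho(\ft)=\frac12\langle c_1(\ft),\delta\rangle$.

\begin{defn}\label{def:ev}
Let $H(\ell)=\bigoplus_{\ft}\HF(M,\ft|_M)\,T^{\rho(\ft)}\subset\HF(M)\otimes\F[\Q]$, where $\ft$ runs over $\mathrm{Spin}^c(Z_\ell)$, and let $H(\ell)_\rho$ be the part with exponent $\rho$. Define
\[
\ev\colon\HF(M_\ell)\to H(\ell),\qquad \ev(y)=\sum_\ft F_{Z_\ell,\ft}(y)\,T^{\rho(\ft)}.
\]
\end{defn}

The function $\rho$ maps the extensions of a given $\mathrm{Spin}^c$ structure on $M$ bijectively onto a coset of $\Z$ in $\Q$. Choosing representatives in $[0,1)$ therefore gives $H(\ell)\cong\HF(M)\otimes\F[T^{\pm1}]$.

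Let $\mathcal K$ be the homology of the knot Floer complex of $\kappa$ over $\mathcal R=\F[\mathcal U,\mathcal V]/(\mathcal{UV})$. It is a finitely generated $\mathcal R$-module. It carries the rational Alexander grading $\mathcal K=\bigoplus_a\mathcal K_a$, in which $\mathcal U$ and $\mathcal V$ have degrees $-1$ and $1$. We use the large surgery formula in the following form.

\begin{thm}\label{thm:large}
If $r=r(\ell)$ is sufficiently large, there are isomorphisms
\[
\HF(M_\ell)\cong\bigoplus_{-r/2\leq a<r/2}\mathcal K_a,\qquad
\mathcal K[\mathcal V^{-1}]_a\cong H(\ell)_{a-r/2},\qquad
\mathcal K[\mathcal U^{-1}]_a\cong H(\ell)_{a+r/2}.
\]
They commute with the action of $H_1(M\setminus\kappa)$ and identify $\ev$ with the sum of the two localisation maps.
\end{thm}

The group $\mathcal K_a$ is the homology of $\widehat A_a$, and the localisation maps are $\widehat v$ and $\widehat h$. Their identification with cobordism maps is proved in \cite[Section 4]{OS04} and \cite[Section 4]{OS11}, see \cite{HL24,HR23} for the indexing. The other components of $\ev$ vanish by the relative adjunction inequality \cite[Theorem 1]{HR23}. Indeed, applied to the cocore with both orientations, it gives $|\rho(\ft)|\leq r/2+C$ whenever $F_{Z_\ell,\ft}\neq0$, where $C$ depends only on $\kappa$.

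Finally, let $B_g\subset\#^{2g}S^1\times S^2$ be the Borromean knot, which is the binding of the genus $g$ open book with trivial monodromy. By \cite[Theorem 9.2]{OS04} its complex is $\bigwedge^*\F^{2g}\otimes\mathcal R$ with zero differential, where $\bigwedge^j$ has Alexander grading $j-g$. A class $\gamma$ in the first homology of the page acts by
\begin{equation}\label{eq:bor}
\gamma\cdot\omega=\mathcal V\,\iota_\gamma\omega+\mathcal U\,PD(\gamma)\wedge\omega .
\end{equation}
By the K\"unneth formula, the module of $\kappa\#B_g$ is $\mathcal K\otimes_\F\bigwedge^*\F^{2g}$, with the same action.

\section{Skein Lasagna Modules}\label{sec:las}

We write $\Kh(J)$ for the mod 2 Khovanov homology of the \textit{mirror} of $J$. This is the convention of $\mathfrak{gl}_2$ homology used in \cite{MN22}, and it is also the one that occurs in \cite{OS05}. Orientations and framings only affect the gradings. By degree we mean homological degree.

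Shumakovitch's operator $\nu$ \cite{Shu14} commutes with births, deaths and saddles, and hence with the differential and with all cobordism maps. If $x$ is the action of a dot, then $\nu x+x\nu=1$. So for non-empty $J$ we have $\Kh(J)=\rKh(J)\oplus x\rKh(J)$, where $\rKh(J)=\ker\nu$ is the reduced homology.

We will use the following remark twice. Suppose a strand is moved over or under a crossing $o$. The maps of the corresponding isotopies of the two resolutions of $o$ commute with the saddle up to homotopy, so they give a homotopy equivalence of mapping cones. The tangles involved are simple in the sense of \cite[Section 8]{BN05}, so a graded homotopy equivalence between their complexes is unique up to homotopy. Therefore:
\begin{itemize}
\item[$(*)$] The Khovanov map of this move has a representative that is filtered by the resolution of $o$, and on each resolution it is the map of the corresponding isotopy.
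\end{itemize}

\begin{defn}[\cite{MWW22}]
A \textit{lasagna filling} of $(W,L)$ consists of disjoint 4-balls $B_i$ in the interior of $W$, a framed oriented surface in their complement running from links $J_i\subset\partial B_i$ to $L$, and labels in $\Kh(J_i)$. The module $\Sk(W,L)$ is spanned by fillings, modulo isotopy, multilinearity, and the replacement of the contents of a larger ball by their image under the cobordism map.
\end{defn}

The module is graded by the total degree of the labels, and it splits according to the class $\alpha\in H_2(W,L)$ of the surface. The operator $\nu$ acts on it by the Leibniz rule. For non-empty $L$ we set $\rS=\ker\nu$, so that $\Sk=\rS\oplus x\rS$ for a dot $x$ near $L$. Neck cutting gives $\Sk(W,U)\cong\Sk(W)\otimes\F[x]/(x^2)$, and hence $\rS(W,U)\cong\Sk(W)$.

Let $(W,L,\alpha)$ be admissible. A surface in the class $\alpha$ is the branch set of a unique double cover of $W$. The monodromy of this cover along a loop in $Y\setminus L$ is the mod 2 intersection number of $\alpha$ with a surface in $W$ bounded by the loop. So the restriction $\widetilde Y$ depends only on $\alpha$. Conversely, a double cover of $Y$ branched along $L$ is dual to a class in $H_2(Y,L;\F)$. Since $H_1(W)=0$, the image of this class in $H_2(W,L;\F)$ lifts to an admissible $\alpha$. Fix $y_0\in Y\setminus L$ and a basepoint of $\widetilde Y$ above it.

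\begin{defn}
A \textit{based filling} $S$ is a surface in the class $\alpha$ as above, with a single parametrised ball $B$ and a non-empty input link $J$, together with an arc in its complement from the north pole of $\partial B$ to $y_0$. A label $v\in\rKh(J)$ gives a class $[S,v]\in\rS(W,L;\alpha)$, which does not depend on the arc. The branched double cover and the lifted arc give a map
\[
F_S\colon\HF(\Sigma(J))\to\HF(\widetilde Y).
\]
\end{defn}

For the rest of the section let $W$ be the 2-handlebody of $K$, with $L\subset S^3\setminus K$. Let $a_j$ be the intersection number of $\alpha$ with the $j$-th cocore. We call this presentation \textit{adapted} if the leading principal minors of the linking matrix are non-zero and every $a_j$ is odd. The first condition can be arranged by handle slides, because a non-degenerate rational form has a complete flag of non-degenerate subspaces. The second can then be arranged by sliding $L$ once over each $K_j$ with $a_j$ even. We assume that the presentation is adapted.

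For a tuple $\bn$ of odd integers $n_j\geq|a_j|$, let $L_\bn$ be the union of $L$ with $n_j$ parallel copies of each $K_j$, oriented so that their algebraic number is $a_j$. Let $S_\bn$ be the based filling formed by $L\times I$ and parallel core discs. By transversality with the cocores, every based filling is isotopic to one of the form
\begin{equation}\label{eq:cableform}
S=S_\bn\circ S',
\end{equation}
where $S'\subset S^3\times I$ is an oriented cobordism from $J$ to $L_\bn$ and the base arc is vertical.

Fix a component $K_j$. The product of $S^1$ with a crossingless tangle is a cobordism between cables. It is a composite of Morse moves and Reidemeister II moves, and it preserves the degree because the writhe of $L_\bn$ is independent of $\bn$. Let $c_i$ be the cup creating the strands $i$ and $i+1$, and let $e_i$ be the corresponding cap followed by $c_i$. The handle formula \cite{MN22}, \cite[Section 3.1]{MWW23} says that $v\mapsto[S_\bn,v]$ identifies $\Sk(W,L;\alpha)$ with the quotient of $\bigoplus_\bn\Kh(L_\bn)$ by the following relations:
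\begin{itemize}
\item braids that preserve the orientations of the strands act trivially;
\item $c_iv\sim0$ and $x_ic_iv\sim v$, where the cup is placed between the positively and the negatively oriented strands.
\end{itemize}

The next lemma is due to Grigsby, Licata and Wehrli \cite{GLW18} in characteristic zero. We recall the argument to show that it applies over $\F$.

\begin{lem}\label{lem:TL}
These cobordisms give an action of the Temperley--Lieb category with loop value $0$. The half twist exchanging the strands $i$ and $i+1$ acts as $1+e_i$.
\end{lem}

\begin{proof}
A loop gives a torus. Neck cutting turns it into a sum of two dotted spheres, which cancel. For the half twist, create two cancelling crossings, carry one of them around $K_j$, and cancel them again. By $(*)$ the middle step is filtered by the resolutions of these two crossings. The Reidemeister II maps involve only the two resolutions of middle degree, which are incomparable. So the composite is a sum of two terms. The braid-like resolution contributes the identity and the other contributes $e_i$.
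\end{proof}

In characteristic zero the handle formula can be rewritten using Jones--Wenzl projectors \cite{HRW22}. Over $\F$ most of these do not exist, but enough of them do. The $n$-th projector exists when all the quantum binomial coefficients of order $n$ are invertible \cite[Appendix]{EL17}. For $n=2^r-1$ all the $\binom nk$ are odd. For such $n$ we can therefore fix an expression
\[
P_n=1+(\text{a sum of non-empty words in the }e_i)\qquad\text{with } P_nc_i=0\text{ for all }i.
\]
Let $u=(x_n+x_{n+1})c_{n+1}$, a map from $n$ to $n+2$ strands. It is induced by a cup followed by a tube between adjacent strands, so it involves no dots. Define
\begin{equation}\label{eq:phi}
\phi=P_{2n+1}\circ u^{(n+1)/2},
\end{equation}
which goes from $n=2^r-1$ strands to $2^{r+1}-1$ strands. We regard $\phi$ as a formal sum of cobordisms. The maps $\phi$ for different components commute, and all direct limits over $\bn$ are taken along them.

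\begin{prop}\label{prop:colim}
The maps $v\mapsto[S_\bn,v]$ are compatible with $u$ and $\phi$. They induce a graded isomorphism $\varinjlim\rKh(L_\bn)\cong\rS(W,L;\alpha)$.
\end{prop}

\begin{proof}
Let $N_\bn$ be the quotient of $\Kh(L_\bn)$ by the images of all cups. With at least three strands we have $c_i=e_ic_{i\pm1}$, so $e_i$ and $c_i$ have the same image. By Lemma \ref{lem:TL}, the braid relations and the relation $c_iv\sim0$ therefore define exactly $N_\bn$, and all braids act trivially on $N_\bn$. It follows that the class of a dotted cup $x_ic_iv$ does not depend on $i$ and equals the class of $uv$. As $u$ takes images of cups into images of cups, the handle formula reads $\Sk(W,L;\alpha)=\varinjlim(N_\bn,u)$.

The projectors give sections of the maps $\Kh(L_\bn)\to N_\bn$. Applying $\phi$ to every component is the same as projecting to $N_\bn$, applying powers of $u$, and then applying the section. So the two direct limits agree. Finally, take the kernel of $\nu$.
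\end{proof}

We finish with two degree bounds. The first is due to Sto\v si\'c \cite{Sto09}, and the second is in the spirit of the comparison results of \cite{RW24}.

\begin{lem}\label{lem:deg}
\begin{enumerate}
\item Orient the positive torus link $T(n,n)$ so that the algebraic number of strands is $2m$. Then $\Kh(T(n,n))$ is supported in degrees at least $-2m^2$.
\item If $K$ is very negative, there is an adapted presentation for which the degrees of $\Kh(L_\bn)$ are bounded above independently of $\bn$.
\end{enumerate}
\end{lem}

\begin{proof}
In this proof we use Bar-Natan's complexes \cite{BN05} without mirroring, and we place the two resolutions of a crossing in degrees $\pm\frac12$. The usual degree is obtained by adding half the writhe. Let $\vartheta_n$ be the $n$-cable of a positive curl. We claim that its complex is equivalent to one in which a crossingless diagram with $k$ through strands occurs only in degrees at most $-k^2/2$.

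We induct on $n$. We have $\vartheta_n=(\vartheta_{n-1}\otimes1)\lambda_n$, where in $\lambda_n$ the last strand encircles the others and has a positive curl. Consider a term of $\vartheta_{n-1}$ with $k$ through strands. Its caps and cups slide through $\lambda_n$, leaving $\lambda_{k+1}$, which has $2k$ crossings and a curl. The curl shifts degrees by $-\frac12$. The identity resolution of $\lambda_{k+1}$ contributes in degree at most $-\frac{k^2}2-k-\frac12=-\frac{(k+1)^2}2$. Every other resolution has at most $k-1$ through strands and contributes in degree at most $-\frac{k^2}2+k-\frac12=-\frac{(k-1)^2}2$. This proves the claim. Taking products gives the bound $-mk^2/2$ for $\vartheta_n^m$.

The closure of $\vartheta_n$ is $T(n,n)$, with writhe $4m^2$ in the situation of (1). So its usual degrees are at most $2m^2$, and (1) follows by mirroring.

For (2), the linking matrix is diagonally dominant and hence negative definite, so no handle slides are needed. Isotope $L$ so that it passes next to each $K_j$. Sliding $L$ over $K_j$ then joins it to one more parallel strand by a small band. The mirror of $L_\bn$ is a blackboard cable with $\vartheta^{m_j}$ inserted along $K_j$, where $m_j>\mathrm{cr}_j$. Replace these twists by terms with $k_j$ through strands. Drag the cups forwards and the caps backwards along $K_j$, by Reidemeister II moves, until they reach the band or each other. The resulting diagram has at most $\sum_j\mathrm{cr}_jk_j^2+C(1+\sum_jk_j)$ crossings, where $C$ is independent of $\bn$. So the term contributes in degrees at most
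\[
\frac12\sum_j(\mathrm{cr}_j-m_j)k_j^2+\frac C2\Big(1+\sum_jk_j\Big),
\]
which is bounded above. The writhe does not depend on $\bn$, so (2) follows.
\end{proof}

\section{Spectral Sequences}\label{sec:ss}

The aim of this section is to show that a link cobordism induces a filtered chain map that computes both its Khovanov map and the Floer map of its branched cover. We first set up notation, then treat cobordisms that avoid the crossings, and finally treat Reidemeister moves.

\subsection{Notation for Spectral Sequences}
Filtrations $\Fil^p$ are decreasing and $d_r$ raises $p$ by $r$. For $r\geq2$ we write $E_r=\mathcal Z_r/\mathcal B_r$ with $\mathcal B_r\subset\mathcal Z_r\subset E_2$. For a finite set $O$ we give $\{0,1\}^O$ the product order, and $|I|$ denotes the sum of the coordinates of $I$.

\begin{lem}\label{lem:red}
Let $C$ be a finite dimensional complex that is graded as a vector space by pairs $(I,b)\in\{0,1\}^O\times\Z$, and whose differential decreases neither $I$ nor $b$. Then there are mutually inverse homotopy equivalences between $C$ and a complex $C^{\mathrm{red}}$, where $C^{\mathrm{red}}_I$ is the $E_2$-page of $C_I$ for the filtration by $b$. These maps and the differential of $C^{\mathrm{red}}$ decrease neither $I$ nor $|I|+b$, and the homotopies do not decrease $I$.
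\end{lem}

\begin{proof}
Apply the homological perturbation lemma twice. First cancel the part of the differential that preserves $(I,b)$. Then cancel the part that preserves $I$ and raises $b$ by one. The second cancellation uses a homotopy $h$ that lowers $b$ by one, but the remaining part $\partial'$ of the differential raises $|I|+b$ by at least one. So $h\partial'$ and $\partial'h$ decrease neither $I$ nor $|I|+b$. They are nilpotent, since each of their components raises one of the two.
\end{proof}

\subsection{Naturality of the Link Surgeries Complex}
A \textit{bouquet} in $M$ is a handlebody $\Gamma\subset M$ made of a ball at the basepoint and solid tori indexed by a finite set $O$. Each solid torus carries a surgery triad of slopes $\infty,0,1$, where $\infty$ is the meridian. For $I\in\{0,1,\infty\}^O$ let $M_I$ be the corresponding surgery.

We use admissible Heegaard multi-diagrams whose surface is $\partial\Gamma$ with further tori summed on near the basepoint. The curves $\bb(I)$ are small translates of the slopes $I$ and of one curve in each further torus. Ozsv\'ath and Szab\'o \cite[Section 4]{OS05} count polygons to define a differential on
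\[
C^{\mathrm{full}}(M,\Gamma)=\bigoplus_{I\in\{0,1,\infty\}^O}\CF(\ba,\bb(I)),
\]
which is filtered by the product of the orders $0<1<\infty$. Let $C(M,\Gamma)$ be the part indexed by $\{0,1\}^O$. Let $\Gamma'$ be the bouquet with one index omitted. They prove that the component $C(M,\Gamma)\to C(M,\Gamma')$ of the full differential is a quasi-isomorphism over each vertex of the smaller cube. We call it a \textit{dropping map}. Dropping maps commute up to homotopy, since the full differential squares to zero. Hence they give a preferred isomorphism $H_*(C(M,\Gamma))\cong\HF(M)$.

\begin{lem}\label{lem:nat}
Let $Z\colon M\to M'$ be a cobordism containing $\Gamma\times[0,1]$, and let $Z_I\colon M_I\to M'_I$ be the surgered cobordisms. For any multi-diagrams at the two ends there is a chain map $C(M,\Gamma)\to C(M',\Gamma)$, filtered by $\{0,1\}^O$, that induces $F_{Z_I}$ at the vertex $I$ and $F_Z$ on total homology. The same holds if we sum only over the $\ft$ for which $c_1(\ft)$ has prescribed values on given classes in $H_2(Z\setminus\Gamma\times[0,1])$.
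\end{lem}

The idea of realising a cobordism as a composition map is taken from \cite{Coh23}.

\begin{proof}
It is enough to construct a filtered map of the full complexes with the stated effect at each vertex, because such a map commutes with the dropping maps up to homotopy.

Let $X$ and $X'$ be the exteriors of $\Gamma$ in $M$ and $M'$. Let $\bb_0$ and $\bb'_0$ be the curves in the further tori of the two diagrams. Sum both families of tori onto $\partial\Gamma$, and on this surface consider
\[
\ba_1=\ba\cup\bb'_0,\qquad \ba_2=\ba'\cup\bb_0,\qquad \bb_1(I)=\bb(I)\cup\bb'_0,
\]
taking small translates as usual. Then $(\ba_2,\ba_1)$ is the amalgamated Heegaard diagram of $-X\cup X'$. The diagrams $(\ba_1,\bb_1(I))$ and $(\ba_2,\bb_1(I))$ are the given ones, summed at the basepoint with standard diagrams of $S^1\times S^2$.

Polygon counts split under such sums, see \cite[Section 3]{LOT16}. So tensoring with the top generator is a filtered chain map from $C^{\mathrm{full}}(M,\Gamma)$ to the complex of $\ba_1$. Likewise, taking the coefficient of the bottom generator is a filtered chain map from the complex of $\ba_2$ to $C^{\mathrm{full}}(M',\Gamma)$. At each vertex these are the 1-handle and 3-handle maps.

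The manifold $Z\setminus\Gamma\times[0,1]$ has boundary $-X\cup X'$. Let $\xi\in\CF(\ba_2,\ba_1)$ be a cycle representing its relative invariant, summed over the allowed $\mathrm{Spin}^c$ structures. By the $A_\infty$ relations, counting polygons with first input $\xi$ gives a filtered chain map from the complex of $\ba_1$ to that of $\ba_2$. To achieve admissibility we first wind $\ba_2$, and then undo the winding by counting polygons whose first input is the top generator. Changes of almost complex structure are handled by continuation maps, as in \cite{Bal11}.

It remains to identify the composite at a vertex $I$. By \cite[Section 9]{Zem21a}, the triangle map is the graph cobordism map of the 4-manifold of the triple $(\ba_2,\ba_1,\bb_1(I))$. This 4-manifold is obtained from the product on its two incoming ends by attaching $U_{\ba_1}\times[0,1]$, where $U_{\ba_1}$ is the handlebody of $\ba_1$. The part of $U_{\ba_1}\times[0,1]$ coming from $\bb'_0$ cancels the 1-handles, and the 3-handles complete the rest to $X\times[0,1]$. We therefore get the cobordism
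\[
(-X\cup X')\sqcup M_I\to M'_I
\]
that glues together the two copies of $X$. Filling its first end with $Z\setminus\Gamma\times[0,1]$ gives $Z_I$, so the composition law finishes the proof.
\end{proof}

\subsection{Link Cobordisms}
Let $D$ be a diagram of a non-empty link on the equator of $S^3$, and base $\Sigma(D)$ at a point above the north pole. A set $O$ of crossings gives a bouquet $\Gamma_O$. Its solid tori are the preimages of small balls around the crossings, and they are joined to the basepoint by lifts of the radial arcs of the upper hemisphere. When $O$ consists of all crossings we write $C(D)$ for $C(\Sigma(D),\Gamma_O)$, filtered by the Khovanov degree. By \cite{OS05} its $E_1$-page is the reduced Khovanov complex. So $E_2=\rKh(D)$, and the total homology is $\HF(\Sigma(D))$.

\begin{thm}\label{thm:funct}
Let $S$ be a cobordism from $D$ to $D'$, given by a movie of non-empty diagrams. Then there is a chain map $f\colon C(D)\to C(D')$ that is filtered of the same degree as $\rKh(S)$, induces $\rKh(S)$ on $E_2$, and induces $F_{\Sigma(S)}$ on total homology.
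\end{thm}

Passing to partial cubes to treat Reidemeister moves is an idea of \cite{Bal11,KM14}.

\begin{proof}
For planar isotopies and Morse moves, apply Lemma \ref{lem:nat} with $O$ the set of all crossings. We treat Reidemeister moves in three steps.

\textit{Step 1: diagrams of unlinks.} Let $D$ be a diagram of an $n$-component unlink. Then $\rKh(D)$ lies in a single degree, so the spectral sequence gives an isomorphism $\eta_D\colon\rKh(D)\to\HF(\Sigma(D))$. Both sides are free $\Lambda_n$-modules of rank one. A tube between adjacent arcs is a composite of two saddles, so Lemma \ref{lem:tube} shows that $\eta_D$ is $\Lambda_n$-linear. Each side has a unique homogeneous generator, for the quantum and the Maslov grading respectively. Call $D$ \textit{standard} if $\eta_D$ matches these generators.

We claim that $D$ is standard if it differs from a crossingless diagram by one Reidemeister I or II move. Let $D_0\subset D$ be the connected subdiagram containing the crossings. The other circles bound disjoint discs below the equator. Apply Lemma \ref{lem:nat} to the cobordism from $D_0$ to $D$ given by these discs. It takes generator to generator on both sides, so we may assume $D=D_0$. If $D_0$ is an unknot, there is nothing to prove. Otherwise it has two components, and we must exclude $\eta_D(1)=1+x_1+x_2$.

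After a shift at each vertex, intersection signs give a $\Z/2$-grading of $C^{\mathrm{full}}$, and the dropping maps are homogeneous for it. In each degree of the $E_1$-page this grading agrees, up to a constant, with half the quantum grading modulo two. Indeed, both are changed by each $x_i+x_j$, and the edge maps are non-zero and homogeneous for both. So $\eta_D(1)$ is homogeneous for the Maslov parity, which proves the claim.

\textit{Step 2: a criterion.} Suppose that $S$ is the trace of an isotopy fixing $\Gamma_O$, for some set $O$ of crossings common to $D$ and $D'$. Assume the following.
\begin{enumerate}
\item For each $I\in\{0,1\}^O$, the partial resolutions $D_I$ and $D'_I$ are standard diagrams of unlinks.
\item The number of $1$-resolutions at which $\rKh(D_I)$ is supported is independent of $I$, and likewise for $D'_I$.
\item The Khovanov map of $S$ has a representative $f'$ that is filtered by $I$ and induces homogeneous module isomorphisms $\rKh(D_I)\to\rKh(D'_I)$.
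\end{enumerate}
We claim that the theorem holds for $S$. Apply Lemma \ref{lem:red}, with $b$ counting the $1$-resolutions outside $O$. Consider the composite
\[
C(D)^{\mathrm{red}}\to C(D)\to C(\Sigma(D),\Gamma_O)\to C(\Sigma(D'),\Gamma_O)\to C(D')\to C(D')^{\mathrm{red}}.
\]
The second arrow is a composite of dropping maps, and the third comes from Lemma \ref{lem:nat}. The fourth is an $I$-filtered homotopy inverse of a composite of dropping maps, which exists because we work over a field. The composite is filtered by $I$, and so by (2) it is filtered by the total degree. Composing with $C(D)\to C(D)^{\mathrm{red}}$ and $C(D')^{\mathrm{red}}\to C(D')$ gives a filtered map $f$ that induces $F_{\Sigma(S)}$.

At the vertex $I$, the map that $f$ induces on $\rKh(D_I)$ is $\eta_{D'_I}^{-1}\psi_*\eta_{D_I}$, where $\psi$ is the diffeomorphism of covers given by the isotopy. By (1) this is the module map that takes generator to generator, so by (3) it agrees with the map induced by $f'$. Now filter the Khovanov complexes by $|I|$. By (2) the first pages lie in a single row, so a filtered chain map is determined on homology by its effect on these pages. Hence $E_2(f)=f'_*$.

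\textit{Step 3: the moves.} For Reidemeister I and II moves, let $O$ be the set of crossings not involved. The criterion applies by Step 1. In particular, these moves preserve standardness.

Next consider the move that pushes a finger of a strand completely under a crossing $o$, creating four new crossings. Let $O$ consist of all the old crossings, including $o$. The strand passes below $o$, so $\Gamma_O$ is fixed. For either resolution of $o$, two Reidemeister II moves remove the new crossings. This gives (1) and (2), and (3) follows from $(*)$. Finally, a Reidemeister III move is isotopic to such a finger move of its lowest strand followed by two Reidemeister II moves.
\end{proof}

A cobordism between non-empty links has a movie of non-empty diagrams, since we may put births first and deaths last. The theorem also shows that the filtration of $\HF(\Sigma(J))$ and the subspaces $\mathcal Z_r,\mathcal B_r\subset\rKh(J)$ do not depend on the diagram.

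\section{Heegaard Floer Homology of $\Sigma(L_\bn)$}\label{sec:limit}

We now compute $\mathcal H=\varinjlim\HF(\Sigma(L_\bn))$, where $\phi$ acts through the branched covers of the cobordisms in \eqref{eq:phi}. We start with the unlink, then treat a single 2-handle, and finally iterate.

For odd $n$, define the \textit{depth} of an element of $\Lambda_n$ of polynomial degree $k$ to be $n-1-k$. Let $\varepsilon\colon\Lambda_n\to\F$ be the projection to depth zero. The maps $u$ and $e_i$ preserve depth and cups raise it by one. We have $\varepsilon c_i=0$ and $\varepsilon u=\varepsilon$, and so $\varepsilon\phi=\varepsilon$.

\begin{lem}\label{lem:unlink}
The limit $\Lambda_\infty=\varinjlim(\Lambda_n,\phi)$ is isomorphic to $\F[s]$ as a graded vector space, where $s$ has depth two. The map $\varepsilon$ corresponds to setting $s=0$.
\end{lem}

\begin{proof}
Modulo cups, two monomials of $R_n$ are equal exactly when they have the same degree, and $u$ is multiplication by $x_{n+1}x_{n+2}$. As in Proposition \ref{prop:colim}, it follows that $\varinjlim R_n$ has one basis element for each number $d\geq0$ of omitted variables. Put $\sigma=x_1+\dots+x_n$. Since $n$ is odd, $R_n=\Lambda_n\oplus\sigma\Lambda_n$. Multiplication by $\sigma$ commutes with cups, caps and $u$. So for every $d\geq0$ the dimensions of $\Lambda_\infty$ in depths $d-1$ and $d$ add up to one.
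\end{proof}

Let $\kappa\subset M$ be as in Section \ref{sec:HF}, with exterior $N$ and longitudes $\ell_k=\ell+k\mu$. For $n=2g+1$ let $\Omega_n$ be the double cover of the disc branched at $n$ points. It has genus $g$ and one boundary component. Define
\[
M_{n,k}=N\cup(S^1\times\Omega_n),
\]
where $S^1$ is glued to $\mu$ and $\partial\Omega_n$ is glued to $\ell_k$. This is the $\ell_k$-surgery on $\kappa\#B_g$ in $M\#Q_n$, where $Q_n=\#^{2g}S^1\times S^2$ is the branched cover of the $n$-component unlink. We use the boundary sum of the rational Seifert surface of $\kappa$ with $\Omega_n$. Definition \ref{def:ev} and the K\"unneth formula then give
\[
\ev_{n,k}\colon\HF(M_{n,k})\to H(\ell_k)\otimes\Lambda_n .
\]

The branched covers of cups, caps and tubes are cobordisms supported in the interior of $S^1\times\Omega_n$. The 2-handles relating $M_{n,k}$, $M_{n,k+1}$ and $M\#Q_n$ are attached in a collar of $\partial N$, so the two kinds of cobordism commute. In the cover of a cup or a cap, the surfaces $\Omega_n$ at the two ends are homologous relative to the boundary, so the exponents $\rho$ match. Tubes act by classes in $H_1(\Omega_n)$, by Lemma \ref{lem:tube}. Hence $\ev_{n,k}$ commutes with cups, caps, $u$ and $\phi$, which act on the target through $\Lambda_n$.

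\begin{prop}\label{prop:one}
For every $k$, the limit
\[
\ev_k\colon A_k:=\varinjlim_n\HF(M_{n,k})\longrightarrow H_k:=H(\ell_k)\otimes\Lambda_\infty
\]
is an isomorphism.
\end{prop}

The framing is fixed while the genus grows, so the large surgery formula does not apply directly. We use the exact triangle to increase the framing first.

\begin{proof}
Let $A_\infty=\HF(M)\otimes\Lambda_\infty$ and $z=T^{1/2}+T^{-1/2}$. Consider the diagram
\begin{equation}\label{eq:ladder}
\begin{tikzcd}
A_\infty\arrow[r] & A_k\arrow[r,"i"]\arrow[d,"\ev_k"] & A_{k+1}\arrow[r,"p"]\arrow[d,"\ev_{k+1}"] & A_\infty\arrow[r]\arrow[d,equal] & A_k\\
0\arrow[r] & H_k\arrow[r,"z"] & H_{k+1}\arrow[r,"T=1"] & A_\infty\arrow[r] & 0.
\end{tikzcd}
\end{equation}
The top row is the limit of the surgery exact triangles of $\kappa\#B_g$, so both rows are exact. The right square commutes by the definition of $\ev$.

For the left square, $i$ attaches a $(-1)$-framed meridian, and $p$ attaches a $(-1)$-framed meridian of that meridian. Blowing down the second curve identifies the composite with $Z_{\ell_k}\#\CPb$. Under this identification the class $\delta$ for $\ell_{k+1}$ differs from the class $\delta$ for $\ell_k$ by the exceptional class. So the blow-up formula gives $\ev_{n,k+1}\circ i=z\,\ev_{n,k}$ for every $n$.

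Since $\mathcal K$ is finitely generated over $\mathcal R$, there is an integer $a_0>0$ with the following properties.
\begin{itemize}
\item The ideal $(\mathcal U,\mathcal V)^{a_0}$ annihilates the kernel of $\mathcal K\to\mathcal K[\mathcal V^{-1}]\oplus\mathcal K[\mathcal U^{-1}]$.
\item For $a\geq a_0$, the map from $\mathcal K_a$ to $\mathcal K[\mathcal V^{-1}]_a$ is bijective and the map to $\mathcal K[\mathcal U^{-1}]_a$ is zero. For $a\leq-a_0$ the same holds with $\mathcal U$ and $\mathcal V$ exchanged.
\end{itemize}
Note that $a_0$ does not depend on $n$.

\textit{Claim 1. If $\ev_k(y)=0$, then $i^my=0$ for some $m$.}

Represent $y$ by $y_n\in\ker\ev_{n,k}$, with $n$ so large that $q=(n+1)/2\geq a_0$, and put $n'=2n+1$. By Lemma \ref{lem:tube},
\[
u^qy_n=\gamma_1\cdots\gamma_q\cdot y',
\]
where $\gamma_1,\dots,\gamma_q\in H_1(\Omega_{n'})$ and $y'$ is the image of $y_n$ under $q$ cups. For every $m$ we have $i^my'\in\ker\ev_{n',k+m}$. For large $m$, Theorem \ref{thm:large} places this kernel inside the kernel of the localisation maps on $\mathcal K\otimes\bigwedge^*\F^{n'-1}$, which is annihilated by $(\mathcal U,\mathcal V)^{a_0}$. By \eqref{eq:bor}, each $\gamma_j$ acts by a matrix with entries in $(\mathcal U,\mathcal V)$. Thus $i^mu^qy_n=0$, and so $i^m\phi(y_n)=0$.

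\textit{Claim 2. For each $h\in H_k$ there is an $m$ such that $z^mh$ is in the image of $\ev_{k+m}$.}

The map $\phi$ preserves depths and exponents of $T$. So there are constants $d$ and $\rho_0$ such that, for all large $n=2g+1$ in the direct system, $h$ is represented by an element $h_n$ with depths at most $d$ and exponents in $[-\rho_0,\rho_0]$. Fix such an $n$ with
\[
g\geq a_0+d+\rho_0-r(\ell_k)/2 .
\]
Then choose $m$ so large that Theorem \ref{thm:large} applies to $\kappa\#B_g$ and $r=r(\ell_k)+m>2g$. Every exponent $\rho$ of $z^mh_n$ satisfies
\[
|\rho|\leq\rho_0+m/2\leq r/2+g-a_0-d .
\]
Let $\omega T^\rho$ be one term of $z^mh_n$. Suppose first that $\rho<0$, and put $a=\rho+r/2$, so that $a_0+d-g\leq a<r/2$. Regard $\omega$ as an element of Alexander grading $a$ in $\mathcal K[\mathcal V^{-1}]\otimes\bigwedge^*\F^{2g}$. It has depth at most $d$, so every product of $d+1$ classes of $H_1(\Omega_n)$ annihilates it. On this module $\gamma$ acts by $\mathcal V\iota_\gamma$. Hence
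\[
\omega\in\bigoplus_{j\leq d}\mathcal K[\mathcal V^{-1}]_{a+g-j}\otimes{\textstyle\bigwedge^j}\,\F^{2g}.
\]
Since $a+g-j\geq a_0$, the element $\omega$ lifts to $\mathcal K\otimes\bigwedge^*\F^{2g}$, and the lift vanishes when $\mathcal U$ is inverted. By Theorem \ref{thm:large}, $\ev_{n,k+m}$ sends the lift to $\omega T^\rho$. The case $\rho\geq0$ is symmetric, with $a=\rho-r/2$ and $j\geq2g-d$. This proves the claim.

We now chase \eqref{eq:ladder}. If $zh=\ev_{k+1}(y)$, then $p(y)=0$. So $y=i(y')$ for some $y'$, and $h=\ev_k(y')$. Together with Claim 2 this shows that every $\ev_k$ is surjective. Hence every $p$ is surjective, and by exactness every $i$ is injective. Claim 1 now shows that $\ev_k$ is injective.
\end{proof}

We return to a 2-handlebody $W$ with an adapted presentation. Let $S$ be a based filling. Evaluating $c_1(\ft)$ on transfers of classes in $H_2(W;\Q)$ assigns a class $\bar c_1(\ft)\in H^2(W;\Q)$ to each $\mathrm{Spin}^c$ structure $\ft$ on the branched cover of $S$. For any function $\chi\colon H^2(W;\Q)\to\F$ put
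\[
F_S^\chi=\sum_\ft\chi(\bar c_1(\ft))F_{\Sigma(S),\ft}.
\]
Taking $\chi=1$ gives $F_S$. This definition makes sense for every admissible triple.

\begin{thm}\label{thm:limit}
There is an isomorphism
\[
\mathcal H\cong\HF(\widetilde Y)\otimes\F[T_1^{\pm1},\dots,T_b^{\pm1},s_1,\dots,s_b].
\]
For every $\chi$, the maps $F^\chi_{S_\bn}$ are compatible with $u$ and $\phi$. The limit of the maps $F_{S_\bn}$ is given by $T_j=1$ and $s_j=0$. In particular it is surjective.
\end{thm}

\begin{proof}
Let $Y_j$ be the surgery on $K_1\cup\dots\cup K_j$. It is a rational homology sphere, because the presentation is adapted. Let $M_j$ be its preimage in the branched cover of $S_\bn$. Then $M_0=\Sigma(L_\bn)$ and $M_b=\widetilde Y$, and $M_j$ depends only on $n_{j+1},\dots,n_b$.

The $j$-th handle $D^2\times D^2$ is covered by $D^2\times\Omega_{n_j}$. As $n_j$ is odd, the preimage $\kappa_j\subset M_j$ of its belt circle is a knot. The transfer of a rational Seifert surface in $Y_j$ is a rational Seifert surface for $\kappa_j$. Further, $M_{j-1}$ is the union of the exterior of $\kappa_j$ with $S^1\times\Omega_{n_j}$. So Proposition \ref{prop:one} and Lemma \ref{lem:unlink} give
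\[
\varinjlim_{n_j}\HF(M_{j-1})\cong\HF(M_j)\otimes\F[T_j^{\pm1},s_j].
\]
The map $\ev$ commutes with the cobordisms on the other cables. Indeed, the supports are disjoint, and the transferred Seifert surfaces at the two ends are homologous. These cobordisms therefore preserve the image of $\ev$, and hence the splitting of $\HF(M_j)$ by exponents modulo $\Z$. So the displayed isomorphism is natural in $n_{j+1},\dots,n_b$. Taking the limits one after another gives the first statement.

Relative to $S^1\times\Omega_{n_j}$, the manifold $D^2\times\Omega_{n_j}$ consists of one 2-handle and $n_j-1$ handles of index three. The 2-handle is the one that defines $\ev$. The 3-handles remove the summand $Q_{n_j}$ and induce $\varepsilon$. The classes $\delta$ used at the $b$ stages are the transfers of a basis of $H_2(W;\Q)$, so the exponents of $T_1,\dots,T_b$ determine $\bar c_1(\ft)$. By the composition law, $F^\chi_{S_\bn}$ is obtained from the iterated map $\ev$ by applying $\chi$ to the exponents and $\varepsilon$ to each $\Lambda_{n_j}$. The remaining statements follow from $\varepsilon u=\varepsilon\phi=\varepsilon$.
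\end{proof}

\section{Lower Bounds for Skein Lasagna Modules}\label{sec:proofs}

We first prove Theorem \ref{thm:A}. We then pass to general simply connected manifolds by blowing up, and finally specialise to contractible ones.

\subsection{The Spectral Sequence of a 2-Handlebody}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Choose an adapted presentation. By Theorem \ref{thm:funct}, each $\phi$ is induced by a filtered chain map of degree zero between the complexes $C(L_\bn)$. Direct limits are exact, so the limits of the pages form a spectral sequence. Its $E_2$-page is $\rS(W,L;\alpha)$ by Proposition \ref{prop:colim}, and part (2) is Theorem \ref{thm:limit}.

By \eqref{eq:cableform} and Theorem \ref{thm:funct}, the subspace $\mathcal Z_r$ of the limit is spanned by the classes $[S,v]$, where $S$ is any based filling and $v\in\mathcal Z_r(J)$. The same holds for $\mathcal B_r$, and $d_r[S,v]=[S,d_rv]$. This description does not involve the handle decomposition, which proves (1).

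For (3), we have $\gr\,\mathcal H=(\varinjlim\mathcal Z_\infty(L_\bn))/\mathcal B_\infty$ and $E_\infty=(\bigcap_r\varinjlim\mathcal Z_r(L_\bn))/\mathcal B_\infty$. So the first embeds in the second. If $K$ is very negative, use the presentation of Lemma \ref{lem:deg}(2), and let $p_0$ bound the degrees. Then $\Fil^p\mathcal H=0$ for $p>p_0$. Also $d_r$ vanishes in degree $p$ for all $\bn$ once $r>p_0-p$. So in each degree the intersection stabilises uniformly in $\bn$, and the two spaces are equal.
\end{proof}

\subsection{Simply Connected 4-Manifolds}

\begin{defn}
For an admissible triple $(W,L,\alpha)$, let
\[
\Fil^p\HF(\widetilde Y)=\sum_S F_S\big(\Fil^p\HF(\Sigma(J))\big),
\]
where $S$ runs over all based fillings and $J$ is the input link of $S$.
\end{defn}

For $W=B^4$ this is the Ozsv\'ath--Szab\'o filtration, by Theorem \ref{thm:funct}. We need two lemmas about blow-ups. The first is a form of handle trading and is presumably known to experts.

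\begin{lem}\label{lem:trade}
If $W$ is simply connected with non-empty connected boundary, then $W\#k\CPb$ is a 2-handlebody for some $k$.
\end{lem}

\begin{proof}
Take a decomposition with one 0-handle and no 4-handles. Let $M$ be the level above the 1-handles, and let $\gamma\subset M$ be a circle meeting the belt sphere of some 1-handle once. The attaching circles of the 2-handles normally generate $\pi_1(M)$. Blow up, and slide the new 2-handle over the old ones until its attaching circle is homotopic to $\gamma$. It then differs from $\gamma$ by isotopy and crossing changes. A crossing change of either sign is achieved by blowing up again and sliding both strands over the new $(-1)$-framed unknot. So after further blow-ups the 1-handle can be cancelled.

This process creates only 2-handles, so we can remove all the 1-handles. Now turn the decomposition upside down and remove the 3-handles in the same way.
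\end{proof}

The second lemma replaces an exceptional sphere by a torus link, as in \cite{MMSW23}. Let $\mathsf E_1,\dots,\mathsf E_k$ be the exceptional spheres in $W\#k\CPb$.

\begin{lem}\label{lem:down}
Let $S$ be a based filling of $W\#k\CPb$ in the class $\alpha+\sum_j2m_j[\mathsf E_j]$. Suppose that $\chi$ depends only on the values of a class on the $\mathsf E_j$. Then
\[
F_S^\chi\big(\Fil^p\HF(\Sigma(J))\big)\subset\Fil^{p-2\sum m_j^2}\HF(\widetilde Y),
\]
where the filtration on the right is that of $(W,L,\alpha)$.
\end{lem}

\begin{proof}
Make $S$ transverse to the $\mathsf E_j$. Join these spheres to the input ball by arcs that miss $S$ and the base arc. Cutting along the boundary of a regular neighbourhood of the ball, the arcs and the spheres gives $S=S_2\circ S_1$. Here $S_2$ is a based filling of $W$ in the class $\alpha$. The surface $S_1$ runs from $J$ to the split union $J\sqcup J'$, where $J'$ is a split union of positive torus links $T(n_j,n_j)$, possibly empty, with algebraic numbers of strands $\pm2m_j$. We have $F_S^\chi=F_{S_2}F_{S_1}^\chi$, so it is enough to consider $S_1$.

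The cobordism $S_1$ is a product outside a small ball away from a diagram $D$ of $J$. Let $O$ be the set of crossings of $D$, and let $D'$ be a diagram of $J'$. By Lemma \ref{lem:nat} and the inverse dropping maps, $F^\chi_{S_1}$ is induced by a chain map $C(D)\to C(D\sqcup D')^{\mathrm{red}}$ that is filtered by $\{0,1\}^O$. By Lemma \ref{lem:deg}(1), the crossings of $D'$ contribute at least $-2\sum m_j^2$ to the degree of every generator of the reduced complex. The map from the reduced complex back to $C(D\sqcup D')$ is filtered by the total degree, which gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Lemma \ref{lem:trade}, some blow-up $W^+$ of $W$ is a 2-handlebody. Regard $\alpha$ as a class in $W^+$, so that all $m_j$ are zero, and choose an adapted presentation. By Theorem \ref{thm:limit}, every element of $\HF(\widetilde Y)$ has the form $F_{S_\bn}(y)$. By Lemma \ref{lem:down} it lies in some $\Fil^p$. So the filtration is exhaustive.

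Next let $G^p\subset\rS(W,L;\alpha)$ be the span of the classes $[S,\bar\zeta]$, where $S$ is a based filling, $\zeta\in\Fil^pC(J)$ is a cycle, and $\bar\zeta$ is its class in degree $p$ of $E_2=\rKh(J)$. We claim that
\begin{equation}\label{eq:sub}
G^p\to\Fil^p\HF(\widetilde Y)/\Fil^{p+1}\HF(\widetilde Y),\qquad [S,\bar\zeta]\mapsto F_S[\zeta],
\end{equation}
is well defined. It is then surjective by definition, which gives the subquotient.

Suppose that $\sum_i[S_i,\bar\zeta_i]=0$. This relation also holds in the module of $W^+$. Let $\chi$ be the indicator function of the classes taking the value $2$ on every exceptional sphere. The $S_i$ miss these spheres, so each sphere lifts to two exceptional spheres in the cover. The blow-up formula therefore shows that $F^\chi_{S_i}$, computed in $W^+$, equals $F_{S_i}$, computed in $W$.

Put each $S_i$ in the form \eqref{eq:cableform} in $W^+$, and apply the maps $u$ to reach a common $\bn$ in the direct system. By Theorem \ref{thm:funct}, Proposition \ref{prop:colim} and Theorem \ref{thm:limit}, we obtain a cycle $\zeta\in\Fil^pC(L_\bn)$ with
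\[
[S_\bn,\bar\zeta]=0\qquad\text{and}\qquad F^\chi_{S_\bn}[\zeta]=\sum_iF_{S_i}[\zeta_i].
\]
Both equations are preserved by $\phi$. By Proposition \ref{prop:colim} we may therefore increase $\bn$ until $\bar\zeta=0$. Then $[\zeta]\in\Fil^{p+1}\HF(\Sigma(L_\bn))$, and Lemma \ref{lem:down} gives $\sum_iF_{S_i}[\zeta_i]\in\Fil^{p+1}\HF(\widetilde Y)$. This proves the claim.

Finally suppose that $W\cup_YW'\cong\#^k\CPb$, and let $0\neq y\in\HF(\widetilde Y)$. Choose an admissible class in $W'$ that induces the cover $-\widetilde Y$. The filtration defined by $W'$ is exhaustive. So by duality there is a based filling $S'$ of $W'$, with input link $J'$, whose reverse $\overline{S'}$ satisfies $F_{\overline{S'}}(y)\neq0$.

For every based filling $S$ of $W$, the union $\overline{S'}\circ S$ is a based filling of $B^4\#k\CPb$, with boundary the mirror $\overline{J'}$. Its class does not depend on $S$. It meets each exceptional sphere an even number of times, because the two branched covers glue together. Lemma \ref{lem:down} for $B^4$ now gives a constant $C$ such that
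\[
F_{\overline{S'}}\big(\Fil^p\HF(\widetilde Y)\big)\subset\Fil^{p-C}\HF(\Sigma(\overline{J'}))
\]
for all $p$. The right side vanishes for large $p$, so $y\notin\bigcap_p\Fil^p$. As $\HF(\widetilde Y)$ is finite dimensional, the filtration is finite, and the inequality follows.
\end{proof}

\subsection{Contractible 4-Manifolds}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Apply Theorem \ref{thm:B} with $L=U$ and $W'=-W$. Then $\widetilde Y=Y\#Y$ and $\rS(W,U)\cong\Sk(W)$, so $\dim\Sk(W)\geq d^2$.

Let $\tau$ be the map induced on $\HF(Y\#Y)$ by the deck transformation, where we move the basepoint to the branch set. Adding a meridian of $U$ to the base arc of a filling $S$ replaces $F_S$ by $\tau F_S$, and it does not change $[S,v]$. Since \eqref{eq:sub} is well defined, $1+\tau$ maps $\Fil^p$ into $\Fil^{p+1}$ for every $p$. Therefore
\[
\operatorname{rank}(1+\tau)\leq\dim(\HF(\widetilde Y)/\Fil^0)+\dim\Fil^1=\sum_{p\neq0}\dim\gr^p\HF(\widetilde Y).
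\]
The deck transformation extends over the 1-handle cobordism from $Y\sqcup Y$ to $Y\#Y$. It exchanges the two incoming ends and preserves the trivalent graph that induces the K\"unneth isomorphism \cite{Zem21a,Zem21b}. So $\tau$ exchanges the two factors of $\HF(Y)\otimes\HF(Y)$, and $1+\tau$ has rank $d(d-1)/2$. This gives the second bound.

Now let $W$ be a Mazur manifold. The integer $d$ is odd because $Y$ is a homology sphere. So it remains to show that $d=1$ implies $W\cong B^4$, a fact that goes back to Conway and Tosun \cite{CT20}. We use the following theorem of Hom and Lidman \cite[Theorem 1.1]{HoL20}. If zero surgery on a null-homologous knot in a rational homology sphere $Y$ is $Y'\#(S^1\times S^2)$ and $\dim\HF(Y')=\dim\HF(Y)$, then $Y'=Y$ and the knot is trivial.

Apply this to the belt circle of the 2-handle, with $Y'=S^3$. We find that $Y=S^3$ and that $W\cup B^4$ is a union of $S^2\times D^2$ and $S^1\times B^3$. Every diffeomorphism of $S^1\times S^2$ extends over $S^1\times B^3$ \cite{LP72}. Hence $W\cup B^4\cong S^4$, and $W\cong B^4$.
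\end{proof}

\end{document}
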